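# Pebble Automata on Trees Cannot Be Determinized

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a nondeterministic tree-walking automaton with 17 states that is equivalent to no deterministic tree-walking automaton with nested pebbles, however many states and pebbles the latter may have. This settles the determinization problem for pebble automata. It also shows that, on finite ordered trees, first-order logic with monadic transitive closure is strictly more expressive than first-order logic with monadic deterministic transitive closure. The lower bound extends to symmetric transitive closure. Our witness is a tree version of a full automaton. We first prove that networks of linear constraints of bounded width cannot recognize its language, and then use this to defeat the operators of a formula one at a time.

## 1. Introduction

Whether nondeterminism can be removed, and at what cost, is among the first questions about any model of automata. On words, many strong lower bounds come from automata whose alphabet contains every relation on their states. Sakoda and Sipser [SS78] introduced such alphabets for two-way automata, and an exponential lower bound for their determinization problem was announced recently [OAI26]. Yan [Yan08] developed the idea into the *full automata technique*, applied it to the complementation and determinization of ω-automata, and suggested carrying it over to tree automata. We take up this suggestion for a model in which even the possibility of determinization has been open.

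A *tree-walking automaton* moves a single head along the edges of its input tree. Bojańczyk and Colcombet proved that these automata cannot be determinized [BC06] and miss some regular tree languages [BC08]. Engelfriet and Hoogeboom [EH99] strengthened the model with finitely many pebbles, which are dropped and lifted in stack order. The resulting *pebble automata* have a logical characterization [EH07]. Deterministic pebble automata correspond to FO+DTC, first-order logic with monadic deterministic transitive closure. Nondeterministic ones correspond to FO+posTC, where unrestricted monadic transitive closure may occur positively. With closures of arbitrary arity these two logics capture L and NL [Imm87], so determinization of pebble automata is the monadic form, on trees, of the L versus NL question.

The closest known result is due to Bojańczyk, Samuelides, Schwentick and Segoufin [BSSS06]. For each $k$ they give a nondeterministic tree-walking automaton that is equivalent to no deterministic automaton with $k$ pebbles. The witness depends on $k$, so it remained possible that extra pebbles always compensate for nondeterminism. This question was left open there and, as far as we know, has stayed open. We answer it.

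**Theorem 1.1.** *There is a nondeterministic tree-walking automaton with 17 states and no pebbles whose language is accepted by no deterministic pebble automaton. This language is not even definable in FO+STC, first-order logic with monadic symmetric transitive closure.*

The proof has two parts. In Section 4 we consider *linear networks*, which place a vector of bounded dimension at each node of a tree and impose local linear constraints. We show that on a suitable tree shape every such network confuses an accepted input with a rejected one. The constraints may differ arbitrarily from node to node. In Section 5 this freedom is used to absorb the inner subformulas of a formula. Once these cannot tell two subtrees apart, the next quantifier or closure operator acts as a linear network on trees assembled from the two subtrees. The consequences are listed in Section 6.

### Relation to Earlier Techniques

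Our counting argument obtains $k^2$ edges from $2k$ edges through a hub, and bounds the total loss of rank along a chain of idempotents. We recall this idea from the work on two-way word automata in [OAI26], and we claim no credit for it. We prove the version we need, for linear relations, from scratch. The lower bound on words needs witnesses with more and more states, whereas we need a single witness. On trees, every level of the recursion can reuse the same states.

Defeating nested tests from the inside out is the strategy of [BSSS06]; see also [tCS10]. Our contribution is to make this induction stay within one fixed language.

## 2. Basic Definitions

A *tree* is finite and ordered, and every node has zero or two children. Leaves and inner nodes carry letters from finite alphabets. We write $t|_w$ for the subtree of $t$ at node $w$. A *context* $C$ is a tree with one leaf replaced by a hole, and $C[t]$ is the result of putting $t$ in the hole. The hole does not count as a node of $C$. A *congruence* is an equivalence $\sim$ on trees, with finitely many classes, such that $t\sim t'$ implies $C[t]\sim C[t']$.

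A *tree-walking automaton* has finitely many states and starts at the root. It sees the current letter and whether the current node is the root, a left child or a right child. It may then change state and move to the parent or to a child. A *pebble automaton* also has finitely many pebbles and sees which of them lie on the current node. It may drop the next unused pebble there, or lift the pebble dropped most recently.

Our formulas have variables ranging over nodes. Atomic formulas test letters, equality, the two child relations and the ancestor relation. A formula $\psi$ with distinguished variables $x,y$ defines a directed graph on the nodes, its other free variables serving as parameters. We consider three operators.

- $[\mathrm{TC}_{x,y}\psi](x',y')$ says that this graph has a path, possibly empty, from $x'$ to $y'$.
- $[\mathrm{DTC}_{x,y}\psi](x',y')$ says the same after deleting all edges that leave nodes of out-degree greater than one.
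- $[\mathrm{STC}_{x,y}\psi](x',y')$ says the same with the directions of edges ignored.

The logics FO+TC, FO+DTC and FO+STC allow the respective operator to be nested freely with quantifiers and Boolean connectives. FO+posTC is the fragment of FO+TC in which every TC lies under an even number of negations.

**Fact 2.1** [EH07]**.** *A tree language is accepted by a deterministic pebble automaton iff it is definable in FO+DTC. It is accepted by a nondeterministic pebble automaton iff it is definable in FO+posTC.*

**Lemma 2.2.** *Every formula of FO+DTC is equivalent to a formula of FO+STC.*

*Proof.* Take a graph with out-degrees at most one, and delete the edge leaving $y'$, if there is one. The set of nodes that reach $y'$ is unchanged, and it is now closed under following edges in both directions. It is therefore the undirected component of $y'$. All the deletions are first-order definable with $y'$ as a parameter. ∎

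Fix a formula $\psi$. A *marked tree* is a tree with some of the free variables of $\psi$ placed on its nodes. Two marked trees $t,t'$ carrying the same variables have the same *$\psi$-type* if $C[t]$ and $C[t']$ agree on $\psi$ for every context $C$ carrying the remaining free variables. The type of a marked tree is determined by the letter and variables at its root together with the types of its immediate subtrees.

All our formulas can be expressed in monadic second-order logic, and so define regular sets of marked trees [TW68]. Hence there are finitely many $\psi$-types. In particular, having the same $\psi$-type is a congruence on unmarked trees, which we denote by $\sim_\psi$.

## 3. A Full Tree-Walking Automaton

As in the full automata technique, we fix a state set, provide a letter for every possible edge, and postpone the search for hard inputs. Let
$$H=\{h,a_1,\dots,a_7,b_1,\dots,b_7\},$$
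and call $h$ the *hub*. The leaf letters are $\bot$ and $\top$. The inner letters are $\#$ and all pairs $\langle p,q\rangle\in H\times H$. We define a set $\operatorname{val}(t)\subseteq H$ by induction, calling $t$ *live* if $h\in\operatorname{val}(t)$ and *dead* otherwise:

- $\operatorname{val}(\bot)=\emptyset$ and $\operatorname{val}(\top)=\{h\}$;
- $\operatorname{val}(\#(l,r))=\operatorname{val}(r)\setminus\{h\}$;
- $\operatorname{val}(\langle p,q\rangle(l,r))$ is $\operatorname{val}(r)\cup\{p\}$ if $l$ is live and $q\in\operatorname{val}(r)$, and is $\operatorname{val}(r)$ otherwise.

Let $L$ be the set of live trees.

Equivalently, a token starts with value $h$ and travels down the rightmost branch, which we call the *spine*. At a node $\langle p,q\rangle$ whose left subtree is live, it may change from $p$ to $q$. It cannot pass $\#$ with value $h$. The tree is live iff the token can arrive at a leaf $\top$ with value $h$.

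**Lemma 3.1.** *$L$ is accepted by a nondeterministic tree-walking automaton with 17 states.*

*Proof.* The states are $H\cup\{\mathit{up},\mathit{back}\}$, and $h$ is initial. In a state $p'\in H$ the automaton has the following moves.

- At $\langle p,q\rangle$ it may go right in state $p'$. If $p'=p$, it may instead go left in state $h$.
- At $\#$ it may go right in state $p'$, provided $p'\ne h$.
- At $\top$ it may switch to $\mathit{up}$, provided $p'=h$.

In state $\mathit{up}$ it accepts if it is at the root. Otherwise it moves to the parent, keeping the state $\mathit{up}$ if it comes from the right and taking the state $\mathit{back}$ if it comes from the left. In state $\mathit{back}$ at $\langle p,q\rangle$ it goes right in state $q$.

By induction on subtrees, the automaton started at $w$ in state $p'\in H$ can reach $w$ in state $\mathit{up}$ iff $p'\in\operatorname{val}(t|_w)$. ∎

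## 4. Linear Networks

### 4.1. Skeletons and Networks

A *skeleton* $S$ is a tree in which some leaves are replaced by *slots*, each slot being a left child or the root. An *assignment* $\sigma$ maps the slots to $\{0,1\}$. Given trees $u_0,u_1$, we obtain $S[\sigma;u_0,u_1]$ by putting $u_{\sigma(w)}$ in each slot $w$. We call $\sigma$ live or dead according as $S[\sigma;\bot,\top]$ is live or dead. A left subtree matters only through its liveness, so

$$\text{if $u_0$ is dead and $u_1$ is live, then $S[\sigma;u_0,u_1]$ is live iff $\sigma$ is live.}\tag{1}$$

Fix a finite field $\mathbb F$.

**Definition 4.1.** Let $V=\mathbb F^s$. A *linear network of width $s$* on $S$ consists of two subspaces $U_w^0,U_w^1\subseteq V$ for each slot $w$, and a subspace $P_w\subseteq V^{1+k}$ for each other node $w$, where $k\in\{0,2\}$ is the number of children of $w$.

Under an assignment $\sigma$, the *output* of a slot $w$ is $U_w^{\sigma(w)}$. The output of any other node $w$ is the set of all $\xi$ such that $(\xi,\eta_1,\dots,\eta_k)\in P_w$ for some $\eta_1,\dots,\eta_k$ in the outputs of the respective children. The output of the network is that of the root.

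The goal of this section is the following theorem.

**Theorem 4.2.** *For every $s$ there is a skeleton on which every linear network of width $s$ has the same output under some dead assignment and some live assignment.*

We measure progress by the *distance* between subspaces,
$$d(U,U')=\dim(U+U')-\dim(U\cap U').$$

**Lemma 4.3.** *Consider a homogeneous linear system together with $m$ further constraints, the $i$-th of which requires a given tuple of variables to lie in a subspace $U_i$. Let $\Pi(U_1,\dots,U_m)$ be the projection of the solution space to a fixed set of variables. Then $\Pi$ is monotone, and whenever $U_i^-\subseteq U_i^+$ for all $i$,*
$$\dim\Pi(U_1^+,\dots,U_m^+)-\dim\Pi(U_1^-,\dots,U_m^-)\le\sum_i(\dim U_i^+-\dim U_i^-).$$
*In particular, for $m=1$ we have $d(\Pi(U),\Pi(U'))\le d(U,U')$.*

*Proof.* The smaller solution space is cut out of the larger one by as many equations as the right-hand side indicates, and projection does not increase codimension. For the last claim take $U^-=U\cap U'$ and $U^+=U+U'$. ∎

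### 4.2. Chains of Idempotent Relations

A *linear relation* on $V$ is a subspace of $V\times V$. Products are compositions of relations, from left to right, and $\mathrm{id}$ is the identity relation. Let $\operatorname{dom}R$ be the first projection of $R$ and let $\ker R=\{\xi:(\xi,0)\in R\}$. The *rank* of $R$ is
$$\rho(R)=\dim\operatorname{dom}R-\dim\ker R.$$

**Lemma 4.4.** *Let $E$ be a linear relation on $V$ with $EE=E$.*

*(i) There are a space $W$ of dimension $\rho(E)$ and linear relations $A\subseteq V\times W$ and $B\subseteq W\times V$ such that $AB=E$ and $BA=\mathrm{id}$. The map $X\mapsto AXB$, defined on linear relations on $W$, is injective and preserves products, ranks and distances.*

*(ii) $d(\mathrm{id},E)\le 3(\dim V-\rho(E))$.*

*Proof.* (i) Let $D,D'$ be the two projections of $E$. Put $W=D/\ker E$, with quotient map $\alpha$. For $\eta\in D'$ put $\beta(\eta)=\alpha(\xi)$, where $(\xi,\eta)\in E$. This is a well-defined linear surjection onto $W$. Let $A$ be the graph of $\alpha$ and let $B$ be the converse of the graph of $\beta$. Then
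$$AXB=\{(\xi,\eta)\in D\times D':(\alpha\xi,\beta\eta)\in X\},$$
and in particular $AB=E$.

Thus $X\mapsto AXB$ takes preimages under a linear surjection. It is therefore injective and preserves distances. It preserves ranks because the domain and kernel of $AXB$ are the preimages under $\alpha$ of those of $X$. Since $A(BA)B=EE=AB$, injectivity gives $BA=\mathrm{id}$, and so products are preserved too.

(ii) As $BA=\mathrm{id}$, every element of $W$ equals both $\alpha\zeta$ and $\beta\zeta$ for some $\zeta$, and then $(\zeta,\zeta)\in E$. Hence $\dim(E\cap\mathrm{id})\ge\rho(E)$. Moreover,
$$\dim E=\dim D+\dim D'-\rho(E)\le2\dim V-\rho(E).$$
Substitute these bounds in $d(\mathrm{id},E)=\dim V+\dim E-2\dim(E\cap\mathrm{id})$. ∎

There are finitely many linear relations on $V$. So there is an integer $r\ge1$, depending only on $V$, such that $R^r$ is idempotent for all of them.

**Lemma 4.5.** *Let $Z,Y_1,\dots,Y_m$ be linear relations on $V$, with $Z$ idempotent. Suppose that all of them lie between two linear relations $R^-\subseteq R^+$ with $\dim R^+-\dim R^-\le K$. Put*
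$$E_0=Z,\qquad E_i=(E_{i-1}Y_iE_{i-1})^r.$$
*Then $\sum_{i=1}^m d(E_{i-1},E_i)\le3K$.*

*Proof.* Factor $E_{i-1}=AB$ as in Lemma 4.4. Then $E_i=AXB$ with $X=(BY_iA)^r$, and $X$ is idempotent because $E_i$ is. Applying Lemma 4.4(ii) to $X$ gives
$$d(E_{i-1},E_i)=d(\mathrm{id},X)\le3\bigl(\rho(E_{i-1})-\rho(E_i)\bigr).$$
It remains to show that $\rho(E_m)\ge\rho(Z)-K$.

Now factor $Z=AB$ through a space $W$. The relation $E_m$ is a product of relations $ZY_iZ$, so $E_m=AXB$ for a product $X$ of relations $BY_iA$. Each of these, as well as $BZA=\mathrm{id}$, lies between $T^-=BR^-A$ and $T^+=BR^+A$. Since $T^-\subseteq\mathrm{id}\subseteq T^+$, there are subspaces $F,G\subseteq W$ with
$$T^-=\{(\zeta,\zeta):\zeta\in F\},\qquad T^+=\{(\zeta,\zeta'):\zeta-\zeta'\in G\}.$$
By Lemma 4.3,
$$\dim W+\dim G-\dim F=\dim T^+-\dim T^-\le K.$$

Both $T^-$ and $T^+$ are idempotent, so the product $X$ also lies between them. Therefore $\operatorname{dom}X\supseteq F$ and $\ker X\subseteq G$, and
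$$\rho(E_m)=\rho(X)\ge\dim F-\dim G\ge\rho(Z)-K.\qquad∎$$

### 4.3. Lower Bound

Fix $s$. Call a skeleton *$c$-good* if every linear network of width $s$ on it has a dead and a live assignment whose outputs are at distance at most $c$. A single slot is $s$-good. Theorem 4.2 asks for a $0$-good skeleton, so it follows from the next lemma.

**Lemma 4.6.** *If $c\ge1$ and there is a $c$-good skeleton, then there is a $(c-1)$-good skeleton.*

*Proof.* Let $S$ be $c$-good. A *block* is the sequence of letters
$$\mathbf b=\langle a_1,h\rangle\cdots\langle a_7,h\rangle\,\langle h,b_1\rangle\cdots\langle h,b_7\rangle\,\#.$$
For a number $\ell$ chosen below, let $S'$ be the skeleton whose spine reads
$$\langle h,a_1\rangle\cdots\langle h,a_7\rangle\;\#\;\mathbf b^{\ell}\;\langle b_1,h\rangle\cdots\langle b_7,h\rangle\;\top.$$
Every $\#$ on this spine has the left child $\bot$. Every other inner node on it is called a *switch* and has a copy of $S$ as its left subtree. The first seven switches are the *entries* and the last seven are the *exits*.

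Take any network of width $s$ on $S'$. It restricts to a network on each copy of $S$. For each copy, choose a dead and a live assignment with outputs at distance at most $c$. We use only these two, and say that the switch is *off* or *on* accordingly. A block *contains* $(i,j)$ if its switches $\langle a_i,h\rangle$ and $\langle h,b_j\rangle$ are both on. Following the token shows that

$$\text{the assignment is live iff, for some $(i,j)$, entry $i$ and exit $j$ are on and a block contains $(i,j)$.}\tag{2}$$

We first make the network homogeneous. For $0\le p<q\le\ell$, consider the segment formed by blocks $p+1,\dots,q$. Once its switches are set, it defines a linear relation between the vector at its first node and the vector at the spine node just below it. Concatenating segments multiplies their relations.

Enumerate $\{1,\dots,7\}^2$ as $e_1,\dots,e_{49}$. Let $Z^{pq}$ be the relation of the segment with all switches off. Let $Y_k^{pq}$ be its relation when the two switches for $e_k$ in block $p+1$ are on and all others are off. Colour $\{p,q\}$ by the tuple
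$$(Z^{pq},Y_1^{pq},\dots,Y_{49}^{pq}).$$
The number of colours is bounded in terms of $V$.

Put $M_0=1$ and $M_k=r(2M_{k-1}+1)$, and let $M=M_{49}$. By Ramsey's theorem we can choose $\ell$, independently of the network, so that there are always $p_0<\dots<p_M$ whose pairs all have the same colour $(Z,Y_1,\dots,Y_{49})$. The relation $Z$ is idempotent, since $Z^{p_0p_2}=Z^{p_0p_1}Z^{p_1p_2}$.

In the segment from $p_0$ to $p_1$, these fifty relations arise by varying only the fourteen switches of one block. Replace the two possible outputs below each of these switches by their intersection, or by their sum. This gives relations $R^-$ and $R^+$, respectively. By Lemma 4.3, all fifty relations lie between them and
$$\dim R^+-\dim R^-\le14c.$$
Lemma 4.5 now yields an index $k$ with
$$d(E_{k-1},E_k)\le\frac{3\cdot14c}{49}<c.$$

Expanding the definitions writes $E_{k-1}$ as a product of at most $M$ factors from $Z,Y_1,\dots,Y_{k-1}$. It writes $E_k$ as a product of at most $M$ factors, one of which is $Y_k$. Both products end in $Z$, so we can pad them with copies of $Z$ to length exactly $M$.

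Realize each product by setting the switches in the $M$ consecutive segments between $p_0$ and $p_M$. In both cases, writing $e_k=(i,j)$, turn on entry $i$ and exit $j$ and turn off all remaining switches. By (2), the first assignment is dead and the second is live. By Lemma 4.3, their outputs are at distance at most $d(E_{k-1},E_k)\le c-1$. ∎

## 5. Transitive Closure Logics

### 5.1. Blind Congruences

Defeating each subformula separately is not enough, since we need one pair of trees that defeats them all. The following definition builds this into the induction.

**Definition 5.1.** A congruence is *coarse* if some class contains both a dead and a live tree. It is *blind* if its intersection with every coarse congruence is coarse.

The following properties are immediate.

- The congruence with one class is both coarse and blind.
- Every blind congruence is coarse.
- The intersection of two blind congruences is blind.
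- A congruence that contains a blind congruence is blind.

**Lemma 5.2.** *Let $\approx$ be a blind congruence and let $\sim$ be a congruence. Suppose there is an $s$ with the following property. For all trees $u_0\approx u_1$ and every skeleton $S$, there is a linear network of width $s$ on $S$ such that any two assignments $\sigma,\sigma'$ with the same output satisfy*
$$S[\sigma;u_0,u_1]\sim S[\sigma';u_0,u_1].$$
*Then $\sim$ is blind.*

*Proof.* Let $\equiv$ be coarse. Since $\approx$ is blind, there are a dead tree $u_0$ and a live tree $u_1$ that are equivalent under both $\approx$ and $\equiv$. Take the skeleton $S$ given by Theorem 4.2 for $s$, and the network given by the hypothesis. Some dead $\sigma$ and live $\sigma'$ have the same output.

The trees $S[\sigma;u_0,u_1]$ and $S[\sigma';u_0,u_1]$ are then $\sim$-equivalent. They are $\equiv$-equivalent because $u_0\equiv u_1$. By (1), the first is dead and the second is live. ∎

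### 5.2. Quantifiers

Let $x$ be a free variable of $\psi$. Let $Q$ be the finite set of $\psi$-types of trees carrying only $x$. The *type of a node* $v$ in a tree $t$ is the type of $t$ with $x$ placed on $v$. Let $N(t)\subseteq Q$ be the set of types of the nodes of $t$, and define
$$t\approx_\psi t'\quad\text{iff}\quad t\sim_\psi t'\text{ and }N(t)=N(t').$$

For a node $w$ with children $w_i$, we have
$$N(t|_w)=\{q_w\}\cup\bigcup_i f_{w,i}\bigl(N(t|_{w_i})\bigr).\tag{3}$$
Here $q_w$ is the type of $w$ in $t|_w$, and $f_{w,i}:Q\to Q$ converts types in $t|_{w_i}$ to types in $t|_w$. Both depend only on the letter at $w$ and the $\sim_\psi$-classes of its immediate subtrees. In particular, $\approx_\psi$ is a congruence.

**Lemma 5.3.** *If $\sim_\psi$ is blind, then so are $\approx_\psi$ and $\sim_{\exists x\psi}$.*

*Proof.* Let $u_0\sim_\psi u_1$, let $S$ be a skeleton, and put $t^\sigma=S[\sigma;u_0,u_1]$. At nodes $w$ of $S$, the $\sim_\psi$-class of $t^\sigma|_w$ does not depend on $\sigma$. Hence neither do $q_w$ and $f_{w,i}$ when $w$ is not a slot.

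Take $V=\mathbb F^Q$. For $N\subseteq Q$, let $N^\perp$ be the space of vectors that vanish on $N$. Give every slot the subspaces $N(u_0)^\perp$ and $N(u_1)^\perp$. At any other node $w$, let $P_w$ be defined by the equations
$$\xi(q_w)=0,\qquad \eta_i=\xi\circ f_{w,i}.$$
By (3) and induction, the output at $w$ is $N(t^\sigma|_w)^\perp$. So the output of the network determines the $\approx_\psi$-class of $t^\sigma$, and Lemma 5.2 shows that $\approx_\psi$ is blind.

Finally, $\approx_\psi$ is contained in $\sim_{\exists x\psi}$. Indeed, let $t\approx_\psi t'$. A witness for $x$ in $C[t]$ that lies in $C$ is also a witness in $C[t']$. A witness that lies in $t$ can be replaced by a node of the same type in $t'$. ∎

### 5.3. Symmetric Transitive Closure

**Lemma 5.4.** *Let $\varphi=[\mathrm{STC}_{x,y}\psi](x',y')$. If $\sim_\psi$ is blind, then so is $\sim_\varphi$.*

*Proof.* Renaming variables does not change the congruence of a formula. Boolean combinations preserve blindness, because the congruence of a combination contains the intersection of the congruences of its parts. We may therefore assume that $x,y$ differ from $x',y'$, that both occur free in $\psi$, and that $\psi$ is symmetric in $x$ and $y$. By symmetry, nodes of the same type are interchangeable as values of $y$ as well as of $x$.

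We apply Lemma 5.2 with the congruence $\approx_\psi$, which is blind by Lemma 5.3. For each two classes of $\sim_\varphi$, choose a context that separates them and carries the free variables of $\varphi$. This gives a finite list of contexts, depending only on $\varphi$.

Fix $u_0\approx_\psi u_1$ and a skeleton $S$, and put $t^\sigma=S[\sigma;u_0,u_1]$. For each context $C$ in the list we build a network of width $|Q|$ on $S$ whose output determines whether $C[t^\sigma]$ satisfies $\varphi$. The direct sum of these networks then meets the hypothesis of Lemma 5.2.

*Groups.* Let $G^\sigma$ be the undirected graph that $\psi$ defines on the nodes of $C[t^\sigma]$. For a node $w$ of $S$ and $q\in N(t^\sigma|_w)$, the *group* $(w,q)$ is the set of nodes that have type $q$ in $t^\sigma|_w$. All members of a group have the same neighbours outside $t^\sigma|_w$. Call the group *active* if there is at least one such neighbour.

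We claim that the following do not depend on $\sigma$:

- (a) the sets $N(t^\sigma|_w)$ and, when $w$ is not a slot, $q_w$ and $f_{w,i}$;
- (b) which groups are active;
- (c) the adjacencies between an inner node $w$ of $S$ and the groups at its children, and between groups at its two different children;
- (d) the edges inside $C$, and the adjacencies between nodes of $C$ and groups at the root of $S$;
- (e) the edges inside the tree in a slot $w$, once $\sigma(w)$ is fixed.

Item (a) holds because $u_0\approx_\psi u_1$. For the others, change $\sigma$ at one slot $w_0$. Match every node outside $w_0$ with itself. Match every node inside $w_0$ with a node of the same type in the new tree placed there, which is possible as $N(u_0)=N(u_1)$.

Matched nodes lie in corresponding groups. The matching also preserves adjacency and non-adjacency of any two nodes that are not both inside $w_0$. If neither is inside, this follows from $u_0\sim_\psi u_1$. If one is inside, it follows from equality of types. Only such pairs occur in (b), (c), (d), and in (e) for $w\ne w_0$. The claim follows.

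*The network.* Call a labelling of a set of nodes by elements of $\mathbb F$ *consistent* if adjacent nodes in that set receive equal labels. Let $O_w^\sigma\subseteq\mathbb F^Q$ consist of those $\xi$ for which $t^\sigma|_w$ has a consistent labelling that takes the value $\xi(q)$ throughout each active group $(w,q)$. This is a subspace, and we shall make it the output at $w$.

At a slot, $O_w^\sigma$ depends only on $\sigma(w)$, by (b) and (e). This defines $U_w^0$ and $U_w^1$. At a leaf that is not a slot, put $P_w=\mathbb F^Q$.

At an inner node $w$ with children $w_1,w_2$, let $P_w$ consist of the triples $(\xi,\eta_1,\eta_2)$ for which some $e\in\mathbb F$ satisfies:

1. $\eta_1(q)=\eta_2(q')$ whenever the groups $(w_1,q)$ and $(w_2,q')$ are adjacent;
2. $\eta_i(q)=e$ whenever the group $(w_i,q)$ is adjacent to $w$;
3. $\eta_i(q)=\xi(f_{w,i}(q))$ whenever $(w_i,q)$ is a group and $(w,f_{w,i}(q))$ is active;
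4. $e=\xi(q_w)$ if $(w,q_w)$ is active.

By (a)–(c), this subspace does not depend on $\sigma$.

We check by induction that the output at $w$ is $O_w^\sigma$. Suppose $(\xi,\eta_1,\eta_2)\in P_w$ with $\eta_i\in O_{w_i}^\sigma$. Every group at a child that is mentioned in conditions 1–3 is active. So the labellings witnessing $\eta_1$ and $\eta_2$, together with the label $e$ at $w$, form a labelling witnessing $\xi\in O_w^\sigma$.

Conversely, take a labelling witnessing $\xi\in O_w^\sigma$. It is constant on each active group $(w_i,q)$. Indeed, either the members of this group have a common neighbour in $t^\sigma|_w$, or the group lies within an active group at $w$. Let $\eta_i(q)$ be this constant, set the remaining coordinates of $\eta_i$ to zero, and let $e$ be the label of $w$. Then $\eta_i\in O_{w_i}^\sigma$ and conditions 1–4 hold.

*Reading off the answer.* A consistent labelling $\lambda$ of $C$ extends to a consistent labelling of $C[t^\sigma]$ iff some $\xi$ in the output of the network satisfies $\xi(q)=\lambda(v)$ whenever a node $v$ of $C$ is adjacent to the root group of type $q$. By (d), the output therefore determines which labellings of $C$ extend. The nodes $x'$ and $y'$ lie in $C$, and they are connected in $G^\sigma$ iff every such labelling gives them the same value. So the output determines whether $\varphi$ holds. ∎

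### 5.4. Results

**Theorem 5.5.** *For every formula $\varphi$ of FO+STC, the congruence $\sim_\varphi$ is blind.*

*Proof.* We use induction on $\varphi$. For an atomic formula the congruence has one class, since the variables are placed in the context. Boolean combinations preserve blindness, as noted above. Quantifiers are covered by Lemma 5.3, and closures by Lemma 5.4. ∎

*Proof of Theorem 1.1.* By Lemma 3.1, a nondeterministic tree-walking automaton with 17 states accepts $L$. Let $\varphi$ be a sentence of FO+STC. By Theorem 5.5, $\sim_\varphi$ is coarse, so some dead tree and some live tree agree on $\varphi$. Hence $\varphi$ does not define $L$. By Lemma 2.2 and Fact 2.1, no deterministic pebble automaton accepts $L$. ∎

**Corollary 5.6.** *On finite ordered trees, FO+DTC is strictly less expressive than FO+posTC, and FO+STC is strictly less expressive than FO+TC.*

*Proof.* The first inclusion follows from Fact 2.1 and the second from the definitions. The language $L$ is definable in FO+posTC by Lemma 3.1 and Fact 2.1, and in neither of the smaller logics by Theorem 1.1 and Lemma 2.2. ∎

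## 6. Summary

In the table, NTWA and DTWA stand for nondeterministic and deterministic tree-walking automata. PA and DPA stand for nondeterministic and deterministic pebble automata, and a subscript bounds the number of pebbles.

| # | Transformation | Previous status | This paper |
|---|---|---|---|
| 1 | NTWA → DTWA | impossible [BC06] | implied by #3 |
| 2 | NTWA → DPA$_k$ | impossible, with a witness depending on $k$ [BSSS06] | one witness for all $k$ |
| 3 | NTWA → DPA | open | impossible |
| 4 | PA → DPA, equivalently FO+posTC → FO+DTC | open | impossible |
| 5 | FO+TC → FO+DTC | open | impossible |
| 6 | FO+TC → FO+STC | no result known to us | impossible |

Three questions are not settled by our argument.

First, are nondeterministic pebble automata closed under complementation? Deterministic ones are [MSS06], and nondeterministic tree-walking automata are not [MO25]. Our induction needs a dead and a live tree that the inner tests cannot distinguish, whereas a nondeterministic inner test can recognize $L$ itself.

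Second, is FO+DTC strictly weaker than FO+STC on trees? Linear networks simulate both operators, so a separation would require a finer invariant.

Third, how small can the skeletons in Theorem 4.2 be? Ours are very large, because of Ramsey's theorem and the idempotent powers. The proof also relies on a bounded number of node types, and so on the closures being monadic. It gives no separation of L from NL.

## References

[BC06] M. Bojańczyk and T. Colcombet. Tree-walking automata cannot be determinized. *Theoretical Computer Science* 350, 2006.

[BC08] M. Bojańczyk and T. Colcombet. Tree-walking automata do not recognize all regular languages. *SIAM Journal on Computing* 38, 2008.

[BSSS06] M. Bojańczyk, M. Samuelides, T. Schwentick and L. Segoufin. Expressive power of pebble automata. In *ICALP*, 2006.

[tCS10] B. ten Cate and L. Segoufin. Transitive closure logic, nested tree walking automata, and XPath. *Journal of the ACM* 57, 2010.

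[EH99] J. Engelfriet and H. J. Hoogeboom. Tree-walking pebble automata. In *Jewels are Forever*, Springer, 1999.

[EH07] J. Engelfriet and H. J. Hoogeboom. Automata with nested pebbles capture first-order logic with transitive closure. *Logical Methods in Computer Science* 3(2), 2007.

[Imm87] N. Immerman. Languages that capture complexity classes. *SIAM Journal on Computing* 16, 1987.

[MO25] O. Martynova and A. Okhotin. Nondeterministic tree-walking automata are not closed under complementation. In *ICALP*, 2025.

[MSS06] A. Muscholl, M. Samuelides and L. Segoufin. Complementing deterministic tree-walking automata. *Information Processing Letters* 99, 2006.

[OAI26] OpenAI. An exponential two-way deterministic state lower bound for one-way liveness. Preprint, github.com/openai/math, September 2026.

[SS78] W. J. Sakoda and M. Sipser. Nondeterminism and the size of two way finite automata. In *STOC*, 1978.

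[TW68] J. W. Thatcher and J. B. Wright. Generalized finite automata theory with an application to a decision problem of second-order logic. *Mathematical Systems Theory* 2, 1968.

[Yan08] Q. Yan. Lower bounds for complementation of ω-automata via the full automata technique. *Logical Methods in Computer Science* 4(1), 2008.
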